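\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb{R}}
\allowdisplaybreaks

\begin{document}
\title{Singular times of large compressible flows\\ with a density-dependent viscosity coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the 2-D compressible Navier--Stokes equations with constant shear viscosity, second
viscosity $\lambda\sim\rho^\beta$ and pressure $P\sim\rho^\gamma$, where $\gamma>1$ and
$0\le\beta<\gamma$. Zhang and Fang obtained global solutions with bounded density from data with
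small energy, bounded density and $H^1$ velocity. We drop all three assumptions. For every datum
of finite energy we construct a global weak solution which has bounded density and regular
velocity outside a closed set of times. In the sublinear range $\beta<1$ this set has box
dimension at most $(1-\beta)/(\gamma-\beta)$, and $\|\rho\|_{L^\infty}^{\gamma-1}$ is locally
integrable in time up to a logarithmic factor. For $\beta\ge1$ the set is empty.
\end{abstract}

\section{Introduction}
We study the Cauchy problem for the barotropic Navier--Stokes system
\begin{equation}\label{NS}
\left\{\begin{array}{l}
\rho_t+\dv(\rho u)=0,\\
(\rho u)_t+\dv(\rho u\otimes u)+\nabla P(\rho)=\mu\Delta u+\nabla((\mu+\lambda(\rho))\dv u)
\end{array}\right.
\end{equation}
in $\R^2\times(0,\infty)$, where $\mu>0$ is constant, under the conditions
\begin{equation}\label{IC}
(\rho,u)\to(\tilde\rho,0)\ \text{ as }|x|\to\infty,\qquad
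(\rho,\rho u)|_{t=0}=(\rho_0,\rho_0u_0).
\end{equation}
The far-field density $\tilde\rho$ is positive, but $\rho_0$ may vanish.

Zhang and Fang \cite[Theorem 1.1]{ZF}, extending the theory of Hoff \cite{Hoff}, constructed
global solutions with a bounded, possibly discontinuous, density. They assumed that
$\rho_0\in L^\infty$, that $u_0\in H^1$, and that the energy is small in terms of these two
norms. We show that finite energy alone gives a global solution which is of this kind at all
times outside a small closed set. Our bound for the size of this set decreases as $\lambda$ grows
faster, and the set disappears once $\lambda$ grows linearly.

Write $\tilde P=P(\tilde\rho)$. At moderate densities we keep the sign conditions of \cite{ZF},
so that neither $P$ nor $\lambda$ has to be monotone:
\begin{equation}\label{H1}
\left\{\begin{array}{l}
P,\lambda\in C([0,\infty))\cap C^\infty((0,\infty)),\quad\lambda\ge0,\quad
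sP'(s),\ s\lambda'(s)\text{ are bounded near }0,\\
P'(\tilde\rho)>0,\qquad (s-\tilde\rho)(P(s)-\tilde P)>0\ \text{ for }s\ge0,\ s\ne\tilde\rho.
\end{array}\right.
\end{equation}
At large densities, say for $s\ge\rho_*$ with $\rho_*\ge2\tilde\rho$, we assume
\begin{equation}\label{H2}
P(s)=As^\gamma,\qquad\lambda(s)=A's^\beta,\qquad\gamma>1,\quad\beta\ge0,
\end{equation}
with $A,A'>0$; if $\beta=0$ we also allow $A'=0$. Pure power laws satisfy these conditions. The
potential energy density, the initial energy, the effective viscous flux and the vorticity are
\begin{gather*}
G(\rho)=\rho\int_{\tilde\rho}^\rho\frac{P(s)-\tilde P}{s^2}ds,\qquad
E_0=\int\Big(\frac12\rho_0|u_0|^2+G(\rho_0)\Big)dx,\\
F=(2\mu+\lambda(\rho))\dv u-P(\rho)+\tilde P,\qquad\omega=\curl u=\partial_1u^2-\partial_2u^1 .
\end{gather*}
We write $\dot g=g_t+u\cdot\nabla g$ and $\|\cdot\|_p=\|\cdot\|_{L^p(\R^2)}$.

\begin{defn}
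A pair $(\rho,u)$ with $\rho\ge0$ and $u\in L^2_{loc}([0,\infty);H^1)$ is a weak solution of
\eqref{NS}--\eqref{IC} if \eqref{NS} holds in the sense of distributions, $\rho$ and $\rho u$
have representatives which are weakly continuous from $[0,\infty)$ to $L^1_{loc}$ and take the
initial values, and for a.e.\ $t>0$
\begin{equation}\label{EI}
\int\Big(\frac12\rho|u|^2+G(\rho)\Big)(t)\,dx
+\int_0^t\!\!\int\big((2\mu+\lambda(\rho))(\dv u)^2+\mu\omega^2\big)dxds\le E_0 .
\end{equation}
\end{defn}

In our main result, $k$ is an absolute constant, and $C$ depends only on
$\mu,\lambda,P,\tilde\rho$ and an upper bound for $E_0$.

\begin{thm}\label{T1}
Assume \eqref{H1}--\eqref{H2} with $\beta<\gamma$. Let $\rho_0\ge0$ and $E_0<\infty$. Then there
are a global weak solution $(\rho,u)$ of \eqref{NS}--\eqref{IC} and a bounded, relatively closed
set $\Sigma\subset(0,\infty)$ with the following properties.
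\begin{description}
\item[(1)] For every compact interval $I\subset(0,\infty)\setminus\Sigma$ and every
$p\in[2,\infty)$,
\begin{equation}\label{reg}
\begin{gathered}
\rho\in L^\infty(\R^2\times I),\qquad u\in L^\infty(I;W^{1,p}),\qquad\dot u\in L^2(I;H^1),\\
F,\ \omega\in L^\infty(I;H^1)\cap L^2(I;W^{1,p}).
\end{gathered}
\end{equation}
Moreover $\|\rho(t)\|_\infty\le C$ for all sufficiently large $t$.
\item[(2)] Let $0\le\beta<1$. For every $r\in(0,\frac12)$, the set $\Sigma$ can be covered by at
most
\begin{equation}\label{cover}
C\,r^{-\frac{1-\beta}{\gamma-\beta}}\,|\log r|^k
\end{equation}
intervals of length $r$. In particular its upper box dimension is at most
$\frac{1-\beta}{\gamma-\beta}<1$. Furthermore
\begin{equation}\label{int}
\sup_{t\ge0}\int_t^{t+1}\frac{\|\rho(s)\|_\infty^{\gamma-1}}{\log^k(2+\|\rho(s)\|_\infty)}\,ds\le C .
\end{equation}
\item[(3)] Let $\beta\ge1$. Then $\Sigma=\emptyset$, and $\|\rho(t)\|_\infty\le C(\sigma)$ for
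$t\ge\sigma>0$. If $\beta>1$, then
\begin{equation}\label{rate}
\|\rho(t)\|_\infty\le C\big(1+t^{-\frac1{\gamma-\beta}}\big),\qquad t>0 .
\end{equation}
\item[(4)] For each $\sigma>0$ there is $\varepsilon(\sigma)>0$ such that
$\Sigma\subset(0,\sigma]$ if $E_0\le\varepsilon(\sigma)$. For each $M$ there is
$\varepsilon'(M)>0$ such that $\Sigma=\emptyset$ and $\rho\in L^\infty(\R^2\times(0,\infty))$ if
$\|\rho_0\|_\infty+\|u_0\|_{H^1}\le M$ and $E_0\le\varepsilon'(M)$.
\end{description}
\end{thm}

\begin{rem}
Part (2) is the main point. It is the counterpart, for \eqref{NS}, of the theorem of Leray
\cite{Leray} and Scheffer \cite{Sch} on the singular times of three-dimensional incompressible
flows. For constant viscosities and $P=A\rho^\gamma$, the system is invariant under
$(\rho,u)\mapsto(R\rho,R^{\frac{\gamma-1}2}u)(R^{\frac{\gamma+1}2}x,R^\gamma t)$. This map
multiplies $\iint|\nabla u|^2$, $\int\|\rho\|_\infty^{\gamma-1}dt$ and the $\frac1\gamma$-th power
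of the length of a time interval by the same factor $R^{-1}$. For $\beta=0$, therefore,
\eqref{cover} and \eqref{int} have the scaling of the energy, up to the logarithms.
\end{rem}

\begin{rem}
The last statement of (4) is the small-energy situation of \cite{ZF}, without external force. For
large data and $\beta<1$ we do not prove that $\Sigma$ is empty; for $\beta=0$ that is the global
regularity problem with constant viscosities. We do not know whether the logarithms can be
removed, and we make no claim of uniqueness.
\end{rem}

Our second result shows that the exponent in \eqref{rate} cannot be lowered, and that Theorem
\ref{T1} does not extend to $\beta>\gamma$. We call a weak solution renormalized if
\begin{equation}\label{ren}
b(\rho)_t+\dv(b(\rho)u)+(\rho b'(\rho)-b(\rho))\dv u=0,\qquad b(\rho)|_{t=0}=b(\rho_0)
\end{equation}
holds weakly for all $b\in C^1([0,\infty))$ with $b'$ and $sb'-b$ bounded. The solutions of
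Theorem \ref{T1} are renormalized.

\begin{thm}\label{T2}
Assume \eqref{H1}--\eqref{H2}. There are data of finite energy and $c>0$ such that every
renormalized weak solution satisfies, for all large $R$,
$$\|\rho(t)\|_\infty>R\qquad\text{for a.e. }t<cR^{\beta-\gamma}(\log R)^{-2}.$$
In particular, if $\beta>\gamma$, the density is unbounded at almost every time.
\end{thm}

The proof of Theorem \ref{T1} rests on the following balance. At density $R$ the pressure
relaxes a compression in a time of order $R^{\beta-\gamma}$. We show in Section \ref{S2} that the
maximum of the density is halved in this time, unless the flow dissipates an energy of about
$R^{\beta-1}$, or the dense region is large enough to be held together by inertia. Each
alternative occurs on a set of times of measure at most about $R^{1-\gamma}$. These measures are
summable over dyadic $R$. Hence, starting from most times, the density of a smooth approximate
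solution descends through all large levels, however high it was. In Section \ref{S3} we pass to
the limit. The compactness argument of \cite{ZF} uses $F\in L^1_tL^\infty_x$, which we do not have
near $\Sigma$ or near $t=0$. Instead we compare two approximate solutions along backward particle
paths, and show that the pressure erases any discrepancy created at high density. Theorem
\ref{T2} is proved in Section \ref{S4}.

We close with an account of earlier work. For $\lambda=\rho^\beta$ and large data, Vaigant and
Kazhikhov \cite{VK} obtained global solutions when $\beta>3$, and Huang and Li \cite{HL} when
$\beta>\frac43$. Recently Fan, Jiang, Li and L\"u \cite{FJLL} reached $\beta>1$, and the case
$\beta=1$ was settled by Fan, Huang and Lei \cite{FHL} on the torus and by Li, Liang and Ye
\cite{LLY} in the plane with vacuum at infinity. The upper bounds for the density in these papers
start from a bounded density and a velocity with square integrable gradient. For $0<\beta<1$ we
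know of no published global result for large data without symmetry. For constant viscosities,
the theory of Lions \cite{Lions} and of Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} gives
large weak solutions, but only finite integrability of the density, while the recent regularity
theorems \cite{LS,XZ} require a smallness condition.

Several of our tools are borrowed. Testing the momentum equation with a potential of a function
of $\rho$ goes back to \cite{Lions}, and the commutator in Lemma \ref{Lpath} to
\cite{VK,Lions}. The functionals in Lemma \ref{LHoff} are those of \cite{Hoff,VK,ZF}, and the
division by $X^2$ there is the device of Foias, Guillop\'e and Temam \cite{FGT}. Lemma
\ref{Lflux} is a variant of the logarithmic flux bound of \cite{FJLL}. Proposition \ref{Pone}
adapts the moment estimate and the counting of levels in \cite{FJLL,LLY}. Particle paths are
compared by the method of Crippa and De Lellis \cite{CDL}.

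\section{A priori estimates}\label{S2}
Fix $\beta'$ with $\max\{1,\beta\}<\beta'<\gamma$. Let $\zeta$ be smooth, with $\zeta=1$ on
$[0,1]$ and $0\le s\zeta'\le(\beta'-\beta)\zeta$, the last inequality being an equality for
$s\ge2$. For an integer $n\ge\rho_*$ put
$$\nu(s)=\nu_n(s)=(2\mu+\lambda(s))\,\zeta(s/n).$$
Throughout this section $2\mu+\lambda$ is replaced by $\nu$, both in \eqref{NS} and in $F$. We
fix data with $\rho_0>0$, $(\rho_0-\tilde\rho,u_0)\in C_c^\infty$ and energy at most $E$. The
classical local theory (see \cite{MN}) gives a solution with positive density and
$(\rho-\tilde\rho,u)\in C^1([0,T^*);H^j)$ for all $j$. It can be continued as long as these norms
and $1/\rho$ stay bounded, and we take $T^*$ maximal.

The constants $c,C,R_0$ depend on $\mu,\lambda,P,\tilde\rho,E$, but not on $n$, on time, or on
the level $R$. We always assume $R\ge R_0$, and enlarge $R_0$ finitely many times. The letter $k$
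denotes absolute constants. We have
\begin{equation}\label{nu}
\nu(s)\ge c(1+s^\beta),\quad|s\nu'|\le C\nu\quad(s>0),\qquad0\le s\nu'\le\beta'\nu\quad(s\ge\rho_*).
\end{equation}
Put $\theta=2^{\beta'-\gamma}$, $\theta'=\frac{1+\theta}2$, $c_1=A(8^{-\gamma}-16^{-\gamma})$, and
$$
L=\log R,\qquad\tau_R=\frac{\nu(R)}{R^\gamma},\qquad\kappa_R=\frac{\nu(R)}R,\qquad
T_R=\frac{3\tau_R}{c_1(\theta'-\theta)} .
$$
By \eqref{nu}, $\tau_R$ is decreasing in $R$, and
\begin{equation}\label{tau}
2^{-\gamma}\tau_R\le\tau_{2R}\le\theta\tau_R,\qquad cR^{-\gamma}\le\tau_R\le CR^{\beta'-\gamma}.
\end{equation}

Let $D=\int(\nu(\dv u)^2+\mu\omega^2)dx\ge\mu\|\nabla u\|_2^2$ and $U=1+D$. The function $G$ is
comparable to $(\rho-\tilde\rho)^2$ on $[0,2\tilde\rho]$ and to $\rho^\gamma$ beyond. The energy
identity therefore gives
\begin{equation}\label{en}
\sup_t\Big(\int(\rho|u|^2+G(\rho))dx+|\{\rho\le\tilde\rho/2\}|
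+\int_{\{\rho\ge2\tilde\rho\}}\rho^\gamma dx\Big)+\int_0^{T^*}D\,dt\le C .
\end{equation}
Since $\int_{\{\rho\le\tilde\rho/2\}}|v|^2\le C\|v\|_4^2\le C\|v\|_2\|\nabla v\|_2$, we get
\begin{equation}\label{poin}
\|v\|_{H^1}^2\le C\int(\rho|v|^2+|\nabla v|^2)dx,\qquad\text{and hence}\quad\|u\|_{H^1}^2\le CU .
\end{equation}
We shall also use the standard inequalities
\begin{equation}\label{sob}
\|v\|_p\le C\sqrt p\,\|v\|_{H^1}\quad(2\le p<\infty),\qquad
r^{-2}\int_{B_r(x)}|v|\le C\sqrt{\log(2+1/r)}\,\|v\|_{H^1}.
\end{equation}

Let $\phi\ge0$ be smooth, radial, supported in $B_1$ and of integral one. Set
$$\phi_r(x)=r^{-2}\phi(x/r),\qquad K_r(x)=\frac{x}{2\pi|x|^2}\int_{|z|>|x|}\phi_r(z)dz .$$
Then $K_r$ is supported in $B_r$, $|K_r|\le1/|x|$, $\dv K_r=\delta_0-\phi_r$, $\curl K_r=0$ and
$\partial_rK_r=\frac xr\phi_r$. As $K_r*g=\nabla\Delta^{-1}(g-\phi_r*g)$, we have
$\|\nabla K_r*g\|_p\le C\max\{p,p'\}\|g\|_p$ for $1<p<\infty$. A convolution of two vector fields
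is taken with the scalar product. With $\nabla^\perp=(-\partial_2,\partial_1)$, the momentum
equation reads
\begin{equation}\label{mom}
\rho\dot u=\nabla F+\mu\nabla^\perp\omega .
\end{equation}
Writing $Z=(F,\omega)$, we deduce that $\|\nabla Z\|_p\le C_p\|\rho\dot u\|_p$ and
\begin{equation}\label{rep}
F-\phi_r*F=K_r*(\rho\dot u),\qquad\mu(\omega-\phi_r*\omega)=K_r^\perp*(\rho\dot u).
\end{equation}
Finally, with $\Lambda(\rho)=\int_{\tilde\rho}^\rho\nu(s)s^{-1}ds$, the mass equation becomes
\begin{equation}\label{Lam}
(\partial_t+u\cdot\nabla)\Lambda(\rho)+P(\rho)=\tilde P-F .
\end{equation}

We measure the size of the dense region by
$$Q_r(t)=\int h(\rho/r)\,dx,\qquad h(z)=(z-1)_+^2/z,\qquad r\ge\rho_* ,$$
which is nonincreasing in $r$. Since $(zh'-h)^2\le4h$, \eqref{ren} and \eqref{en} give
\begin{equation}\label{Q}
|\{\rho\ge2r\}|\le2Q_r\le Cr^{-\gamma},\qquad\Big|\frac d{dt}\sqrt{Q_r}\Big|\le\sqrt{D/\nu(r)} .
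\end{equation}
The first lemma says that the dense region is seldom large. It needs no upper bound for $\rho$.

\begin{lem}\label{Larea}
If $a\ge R^{-\gamma-2}$ and $J\subset[0,T^*)$ is a compact interval with $|J|\le2$, then
$$|\{t\in J:Q_R(t)\ge a\}|\le CL^k\Big(R^{1-\gamma}+\frac{\tau_R}{aR^\gamma}\Big).$$
\end{lem}

\begin{proof}
In this proof $f\lessapprox g$ means $f\le CL^kg$.

\emph{Step 1: choice of a level.} Let $N=\lceil5L\rceil$ and $\eta=1/(8N)$. The levels
$R(1+\eta)^{-3j}$, $0\le j\le N$, lie in $[R/2,R]$. Suppose $Q_R(t)\ge a$. As
$2^Na\ge R^{1-\gamma}>Q_{R/2}(t)$, there are two consecutive levels $r_0<r_3$ with
$a\le Q_{r_3}(t)\le Q_{r_0}(t)\le2Q_{r_3}(t)$. Thus, for some $m\in[a/2,CR^{-\gamma}]$ which is an
integer power of $2$,
\begin{equation}\label{pair}
Q_{r_0}(t)\le2m,\qquad Q_{r_3}(t)\ge m/2 .
\end{equation}
There are at most $CL^2$ pairs $(r_0,m)$. It is therefore enough to fix one pair and to estimate
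the measure of the set of $t\in J$ satisfying \eqref{pair}.

Put $r_i=(1+\eta)^ir_0$ and $\Omega=\{\rho\ge r_1\}$. In Steps 2 and 3 we consider any time at
which $Q_{r_0}\le8m$. Since $h(z)\ge\eta^2z/4$ for $z\ge1+\eta$, we then have
\begin{equation}\label{Om}
|\Omega|+R^{-1}\int_\Omega\rho\,dx\le C\eta^{-2}m .
\end{equation}

\emph{Step 2: pressure and viscosity.} Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=0$ on
$[0,r_2]$, $\chi=1$ on $[r_3,\infty)$ and $|s\chi'|\le C/\eta$. With a large constant $C_2$, set
$$b=\chi(\rho),\qquad\ell^2=C_2\eta^{-3}m,\qquad\bar b=\phi_\ell*b,\qquad
\mathcal P=\int P(\rho)b\,dx\ge P(r_2)\int b\,dx .$$
We have $\int\bar b=\int b\le|\Omega|$ and $\|\bar b\|_\infty\le C\ell^{-2}\int b$. Splitting at
$\rho=r_1$ and $\rho=r_3$, and using \eqref{Om},
$$
\int P\bar b\le P(r_1)\int b+\|\bar b\|_\infty\big(P(r_3)|\Omega|+\mathcal P\big)
\le\Big(1-\frac\eta2+\frac{C\eta}{C_2}\Big)\mathcal P\le\Big(1-\frac\eta4\Big)\mathcal P ,
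$$
which fixes $C_2$. By \eqref{nu}, $\nu(s)\le C\tau_R(R^\gamma+P(s))$ for all $s\ge0$. Hence
$$
\Big|\int\nu\dv u\,(b-\bar b)\Big|\le\Big(D\int\nu\,(b+\bar b)\Big)^{1/2}
\le C(D\tau_R\mathcal P)^{1/2}\le\frac\eta8\mathcal P+\frac C\eta\tau_RD .
$$
The field $V=K_\ell*b$ satisfies $\dv V=b-\bar b$ and $\curl V=0$. Testing \eqref{mom} with $V$
gives $\int\rho\dot u\cdot V=\int(P-\nu\dv u)(b-\bar b)$. With $\Psi=\int\rho u\cdot V$, we obtain
\begin{equation}\label{test}
\frac\eta8\mathcal P\le\Psi'-\int\rho u\cdot\dot V\,dx+\frac C\eta\tau_RD .
\end{equation}

\emph{Step 3: inertia.} Take $p=L$ and $\frac1q=1-\frac2p$. Note that $m^{-1/p}\le C$,
$\ell\le1$ and $\ell\lessapprox\sqrt m$. Interpolating between \eqref{Om} and the $L^\gamma$ bound
in \eqref{en}, we find $\|\rho1_\Omega\|_q\lessapprox Rm$. Also $\|b\|_q\lessapprox m$, and
$\|u\|_p+\|u\|_{2p}\lessapprox\sqrt U$ by \eqref{sob}. For any vector field $v$ it follows that
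\begin{equation}\label{dual}
\Big|\int\rho u\cdot v\Big|\le\|u\|_p\big(R\|v\|_{p'}+\|\rho1_\Omega\|_q\|v\|_p\big)
\lessapprox R\sqrt U\big(\|v\|_{p'}+m\|v\|_p\big).
\end{equation}
By \eqref{ren},
$$\dot V=u\cdot\nabla V-\partial_jK_\ell*(bu^j)-K_\ell*g,\qquad g=(\rho\chi'(\rho)-\chi(\rho))\dv u .$$
The first two terms have $L^p$ norm $\lessapprox\|u\|_{2p}\|b\|_{2p}\lessapprox\sqrt U$, and
$L^{p'}$ norm $\lessapprox\|u\|_p\|b\|_q\lessapprox m\sqrt U$. As $g$ is supported in $\Omega$,
$$
\|K_\ell*g\|_p\le\|K_\ell\|_{\frac{2p}{p+2}}\|g\|_2\lessapprox\sqrt U,\qquad
\|K_\ell*g\|_{p'}\le C\ell|\Omega|^{\frac12-\frac1p}\|g\|_2\lessapprox m\sqrt U .
$$
Moreover $\|V\|_s\le C\ell\|b\|_s$ for $1\le s\le\infty$. So \eqref{dual} yields
\begin{equation}\label{inert}
\Big|\int\rho u\cdot\dot V\Big|\lessapprox RmU,\qquad|\Psi|\lessapprox Rm^{3/2}\sqrt U .
\end{equation}
By \eqref{en} we also have
$|\Psi|^2\le C\int\rho|V|^2\le CR\|V\|_2^2+C\|V\|_\infty^2\int_\Omega\rho\lessapprox Rm^2$.

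\emph{Step 4: integration.} Let $w(t)=\min\{1,(2-\sqrt{Q_{r_0}/(2m)})_+\}$. It vanishes when
$Q_{r_0}\ge8m$, and $|w'|\le C\sqrt{D/m}$ by \eqref{Q}. Multiply \eqref{test} by $w$, integrate
over $J$, and integrate $w\Psi'$ by parts. Step 3 gives
$\int_Jw\mathcal P\,dt\lessapprox Rm+\tau_R$. At the times satisfying \eqref{pair} we have $w=1$
and $\mathcal P\ge P(r_3)Q_{r_3}\ge cR^\gamma m$. Since $m\ge a/2$, the lemma follows.
\end{proof}

Next we work on intervals on which $\rho\le R$. Put
$$X=1+\int\Big(\frac{F^2}\nu+\mu\omega^2\Big)dx,\qquad B=\int\rho|\dot u|^2dx,\qquad W=X^2+B .$$

\begin{lem}\label{LHoff}
Suppose that $\rho\le R$ on a time interval $I$ with $|I|\le1$. Let
$\Pi=1+\sup_I\int(P-\tilde P)^2\nu^{-1}dx$. Then $\Pi+\int_IX\,dt\le R^C$, and on $I$
\begin{gather}
X'+B\le C\|Z\|_\infty D+C\tau_R^{-1}\sqrt{XD},\label{X1}\\
X'+B\le R^CX^2,\qquad B'+c\|\dot u\|_{H^1}^2\le R^CX(B+1),\qquad
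W'+c\|\dot u\|_{H^1}^2\le R^CXW.\label{X2}
\end{gather}
Moreover $\int_IW^{1/3}dt\le R^C$.
\end{lem}

\begin{proof}
By \eqref{en}, $\|P-\tilde P\|_2+\|P-\tilde P\|_\infty\le R^C$. Clearly
\begin{equation}\label{XD}
D\le2X+2\Pi,\qquad X\le2D+2\Pi,
\end{equation}
which gives the first assertion. Ladyzhenskaya's inequality and the div-curl estimate give
\begin{equation}\label{L4}
\|Z\|_4^4+\|\nabla u\|_4^4\le R^C(XB+1).
\end{equation}
A direct computation shows that
\begin{equation}\label{dots}
\dot F=\nu\dv\dot u-\nu\,\partial_iu^j\partial_ju^i-\rho\nu'(\dv u)^2+\rho P'\dv u,\qquad
\dot\omega=\curl\dot u-\omega\dv u,
\end{equation}
$$
X'=\int\Big(\frac{2F\dot F}\nu+2\mu\omega\dot\omega
+\Big(\frac{F^2}\nu\Big(1+\frac{\rho\nu'}\nu\Big)+\mu\omega^2\Big)\dv u\Big)dx .
$$
By \eqref{mom}, $B=-\int(F\dv\dot u+\mu\omega\curl\dot u)$. We use
$F/\nu=\dv u-(P-\tilde P)/\nu$ and $(|\rho P'|+|P-\tilde P|)/\nu\le C/\tau_R$ to get
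$$X'+2B\le C\int|Z||\nabla u|^2dx+C\tau_R^{-1}\sqrt{XD}.$$
This implies \eqref{X1}. By \eqref{L4}, the integral is also at most $R^C(XB+1)^{1/2}X^{1/2}$,
which gives the first inequality in \eqref{X2}.

Now apply $\partial_t+\dv(u\,\cdot)$ to \eqref{mom}, using the identity
$\partial_t\partial_jg+\dv(u\,\partial_jg)=\partial_j(\dot g+g\dv u)-\dv(g\,\partial_ju)$, and test
with $\dot u$. We find
$$\frac12B'+\int(\dot F\dv\dot u+\mu\dot\omega\curl\dot u)dx\le C\int|Z||\nabla u||\nabla\dot u|dx .$$
By \eqref{dots}, $B'+\mu\|\nabla\dot u\|_2^2\le R^C(\|Z\|_4^4+\|\nabla u\|_4^4+D)$. Together with
\eqref{L4} and \eqref{poin}, this gives the rest of \eqref{X2}. Finally, dividing the first
inequality in \eqref{X2} by $X^2$, we get $\int_IW/X^2\le R^C$. Hence
$\int_IW^{1/3}\le(\int_IW/X^2)^{1/3}(\int_IX)^{2/3}\le R^C$.
\end{proof}

By the last assertion, there is a constant $m_0$ with the following property:
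\begin{equation}\label{start}
\text{if $\rho\le R$ on an interval of length $R^{-\gamma-1}$, then $W\le R^{m_0}$ at some point of it.}
\end{equation}
We call $I=[t_0,t_1]$ \emph{$R$-admissible} if $|I|\le T_R$, $\rho\le R$ on $I$, and
$W(t_0)\le R^{m_0}$. On such an interval, divide the first and third inequalities in \eqref{X2} by
$X$ and $W$ respectively. Since $W^{1/2}\le2X+B/X$, we obtain
\begin{equation}\label{poly}
\sup_I\log W+\int_I\Big(W^{1/2}+\frac{\|\dot u\|_{H^1}^2}W\Big)dt\le R^C .
\end{equation}
This crude bound will enter only through its logarithm.

\begin{lem}\label{Lflux}
Let $I$ be $R$-admissible, let $\Pi$ be as above, and let $e=\int_I\|\rho\|_\infty D\,dt$. For
every measurable $S\subset I$,
$$\int_S\|F\|_\infty dt\le CL\,(e+R\Pi|S|)^{1/2}(e+1)^{1/2}+R^{-1}.$$
\end{lem}

\begin{proof}
Let $r_\pm=R^{\pm m_1}W^{-1/4}$. Use \eqref{rep} with $r=r_+$, and split the kernel at $|x|=r_-$.
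Applying the Cauchy--Schwarz inequality outside and \eqref{sob} inside, we get
$$
\|Z\|_\infty\le C\sqrt{m_1L\|\rho\|_\infty B}+g,\qquad
g=\frac{C\|Z\|_2}{r_+}+CRr_-\sqrt{\log(2+1/r_-)}\,\|\dot u\|_{H^1}.
$$
By \eqref{poly}, $g\le\sqrt{m_1}\,R^{C-m_1}(W^{1/2}+\|\dot u\|_{H^1}^2/W)$, with $C$ independent of
$m_1\ge1$. We fix $m_1$ so large that $\int_Ig\,dt\le R^{-1}$. Let $Y=X+\Pi$. By \eqref{XD},
$D\le2Y$ and $Y\le2D+3\Pi$. Dividing \eqref{X1} by $Y$, we find
$$(\log Y)'+\frac B{2Y}\le CL\|\rho\|_\infty D+Cg+C\tau_R^{-1}.$$
Since $\log Y(t_0)\le CL$, this gives $\int_IB/Y\le CL(e+1)$. It remains to observe that
$$\int_S\|Z\|_\infty\le C\Big(L\int_S\|\rho\|_\infty Y\Big)^{1/2}\Big(\int_I\frac BY\Big)^{1/2}+R^{-1}.$$
\end{proof}

We say that a time $t\ge0$ is \emph{$R$-good} if $t+T_R<T^*$ and
\begin{equation}\label{good}
\int_t^{t+T_R}D\,ds\le L^{-4}\kappa_R,\qquad Q_{R/32}(t)\le L^{-4}\kappa_R\tau_R .
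\end{equation}
After a good time, the right side of \eqref{Lam} is on average too small to balance the pressure
at density $R/8$.

\begin{lem}\label{Lpath}
Let $t$ be $R$-good and let $I\subset[t,t+T_R]$ be $R$-admissible. For every particle path
$y(s)$ and all $s_0<s_1$ in $I$,
$$\int_{s_0}^{s_1}\big(\tilde P-F(y(s),s)\big)ds\le P(R/16)(s_1-s_0)+C\nu(R)/L .$$
\end{lem}

\begin{proof}
Write $\kappa=\kappa_R$. From \eqref{good}, \eqref{Q} and $T_R\le C\kappa R^{1-\gamma}$ we have
\begin{equation}\label{small}
\int_IU\,ds\le2L^{-4}\kappa,\qquad\sup_I|\{\rho\ge R/16\}|\le CL^{-4}\kappa\tau_R .
\end{equation}
Let $\epsilon=R^{-m_3}$, with a constant $m_3$ chosen below, and let
$$\ell(s)^2=\epsilon^2+\kappa\min\{s-s_0,s_1-s\}.$$
Then $|\ell'|=\kappa/(2\ell)$ and $\int_{s_0}^{s_1}\ell^{-2}ds\le CL/\kappa$. We decompose
$$\tilde P-F=-(F-\phi_\epsilon*F)+\phi_\ell*(P-\nu\dv u)-(\phi_\epsilon-\phi_\ell)*F .$$

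\emph{Small scales.} Let $S=\{s\in I:W>R^{m_2}\}$. By \eqref{poly} we can fix $m_2$ so that
$R\Pi|S|\le R^{-1}$. Since $e\le L^{-4}\nu(R)$ and $\nu(R)\ge2\mu$, Lemma \ref{Lflux} gives
$\int_S\|F\|_\infty\le C\nu(R)/L$. Next, \eqref{poly} gives
$\int_{I\setminus S}\|\dot u\|_{H^1}\le R^C$, while \eqref{rep} gives
$\|F-\phi_\epsilon*F\|_\infty\le CR\epsilon^{1/2}\|\dot u\|_4$. We can thus fix $m_3$ so that
$$\int_I\|F-\phi_\epsilon*F\|_\infty ds\le C\nu(R)/L .$$

\emph{Large scales.} By \eqref{small},
$$\phi_\ell*(P-\nu\dv u)\le P(R/16)+CL^{-4}\kappa\,\nu(R)\,\ell^{-2}+C\sqrt{\nu(R)D}\,\ell^{-1}.$$
The integrals of the last two terms over $[s_0,s_1]$ are at most $C\nu(R)L^{-3}$ and
$C\sqrt{\nu(R)}L^{-3/2}$.

\emph{Intermediate scales.} Let $\mathcal K=K_{\ell(s)}-K_\epsilon=\int_\epsilon^{\ell(s)}\frac xr\phi_r\,dr$.
Then $\|\nabla\mathcal K\|_1\le CL$, $\|\nabla\mathcal K\|_2\le C/\epsilon$, and
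$(\phi_\epsilon-\phi_\ell)*F=\mathcal K*(\rho\dot u)$. The function
$s\mapsto(\mathcal K*(\rho u))(y(s),s)$ vanishes at $s_0$ and at $s_1$, because $\ell=\epsilon$
there. By the mass equation its derivative is $(\mathcal K*(\rho\dot u))(y)+N_1+N_2$, where
$$
N_1=\ell'\,(\partial_\ell K_\ell*(\rho u))(y),\qquad
N_2=\int(u^j(y)-u^j(x))\,\partial_j\mathcal K(y-x)\cdot(\rho u)(x)\,dx .
$$
So it suffices to bound the integrals of $|N_1|$ and $|N_2|$. By \eqref{sob},
$|N_1|\le CR\kappa\ell^{-1}\sqrt{LU}$, and therefore $\int|N_1|\le C\nu(R)/L$. By \eqref{en},
$$|N_2|\le C\min\big\{RL\|u\|_\infty^2,\ \sqrt R\,\epsilon^{-1}\|u\|_\infty\big\}.$$
For $r=R^{-m_4}$, \eqref{sob} and Morrey's inequality give
$\|u\|_\infty\le C\sqrt{m_4LU}+Cr^{1/2}\|\nabla u\|_4$. According to which of these two terms is
larger, we use the first or the second bound for $N_2$:
$$|N_2|\le Cm_4RL^2U+C\sqrt R\,\epsilon^{-1}r^{1/2}\|\nabla u\|_4 .$$
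By \eqref{L4} and \eqref{poly}, $\int_I\|\nabla u\|_4\le R^C$. For a large constant $m_4$ we
conclude that $\int|N_2|\le C\nu(R)L^{-2}$.
\end{proof}

\begin{lem}\label{Lstep}
Let $t$ be $R$-good, and suppose that $\rho\le R/2$ on an interval
$[t',t'+R^{-\gamma-1}]\subset[t,t+\theta T_R]$. Then $\rho\le R$ on $[t',t+T_R]$, and
$\rho\le R/4$ on $[t+\theta'T_R,t+T_R]$.
\end{lem}

\begin{proof}
Choose $t_0$ in the given interval by \eqref{start}. Let $I=[t_0,t_1]\subset[t_0,t+T_R]$ be the
largest interval on which $\rho\le R$; it is admissible. Let $\varrho(s)$ be the density along a
particle path. If $\varrho\ge R/8$ on $[s_0,s_1]\subset I$, then \eqref{Lam} and Lemma
\ref{Lpath} give
\begin{equation}\label{ode}
\Lambda(\varrho(s_1))-\Lambda(\varrho(s_0))\le-c_1R^\gamma(s_1-s_0)+C\nu(R)/L .
\end{equation}
Both $\Lambda(R)-\Lambda(R/2)$ and $\Lambda(R/4)-\Lambda(R/8)$ are at least $c\nu(R)$. Thus, during
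$I$, $\varrho$ can pass neither from $R/2$ to $R$, nor from $R/8$ to $R/4$. The first fact shows
that $t_1=t+T_R$. The interval $[t_0,t+\theta'T_R]$ has length at least $3\tau_R/c_1$, whereas
$\Lambda(R/2)-\Lambda(R/8)\le2\nu(R)$. By \eqref{ode}, $\varrho$ falls below $R/8$ somewhere in
this interval. By the second fact, it then stays below $R/4$.
\end{proof}

Iterating this lemma downwards from infinity removes every trace of the initial density.

\begin{prop}\label{Pdown}
If $t$ is $2^jR$-good for all integers $j\ge0$, then $\rho\le R/4$ on $[t+\theta'T_R,t+T_R]$.
Moreover $T^*=\infty$.
\end{prop}

\begin{proof}
The first conclusion holds with $2^jR$ in place of $R$ when $j$ is large, because $\rho$ is
bounded on $[t,t+T_R]$. If it holds at a level $2R'$, then by \eqref{tau} Lemma \ref{Lstep} applies
at the level $R'$, and it holds there. Descending induction proves it for $R$.

For fixed $n$ we have $\nu(R)\ge c(n)R^{\beta'}$ with $\beta'>1$. By \eqref{en} and \eqref{Q}, both
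inequalities in \eqref{good} are then automatic for $R\ge R(n)$. Hence $\rho\le R$ on $[T_R,T^*)$
for such $R$, and $\rho$ is bounded on $[0,T^*)$.

The continuation argument is now standard; cf.\ \cite{VK,HL}. Suppose $T^*<\infty$, and let
constants depend on the solution. By \eqref{X2}, $W$ is bounded and $\dot u\in L^2(0,T^*;H^1)$.
Thus $z=1+\|Z\|_{W^{1,4}}\in L^2(0,T^*)$. As $\|\dv u\|_\infty\le Cz$, the density is bounded away
from zero. For $y=2+\|\nabla\rho\|_4$ we have
$$
\|\nabla^2u\|_4\le Czy,\qquad y'\le C\|\nabla u\|_\infty y+C\|\nabla^2u\|_4,\qquad
\|\nabla u\|_\infty\le Cz\log(2+\|\nabla^2u\|_4),
$$
the last by the Beale--Kato--Majda inequality \cite{BKM}. Gronwall's inequality bounds $\log y$,
so that $\nabla u\in L^2(0,T^*;W^{1,4})$. The usual $H^j$ energy estimates then bound all Sobolev
norms up to $T^*$, a contradiction.
\end{proof}

\begin{prop}\label{Pcover}
Let $J\subset[0,\infty)$ be an interval of length one. The set
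$\{s\in J:s\ge T_R,\ \|\rho(s)\|_\infty>R\}$ can be covered by at most $CL^kR/\nu(R)$ closed
intervals of length $2T_R$ centered in $J$.
\end{prop}

\begin{proof}
By Fubini's theorem, the first condition in \eqref{good} fails on a set of measure at most
$CT_RL^4/\kappa_R\le CL^4R^{1-\gamma}$. For the second, we apply Lemma \ref{Larea} at the level
$R/32$ with $a=L^{-4}\kappa_R\tau_R$, for which $\tau_R/(aR^\gamma)\le CL^4R^{1-\gamma}$. Let
$\mathcal B_R$ be the set of times which fail to be $2^jR$-good for some $j\ge0$. Summing over $j$,
\begin{equation}\label{bad}
|\mathcal B_R\cap J'|\le CL^kR^{1-\gamma}\qquad\text{for every interval $J'$ with }|J'|\le2 .
\end{equation}
If $s\ge T_R$ and $\|\rho(s)\|_\infty>R$, then $[s-T_R,s-\theta'T_R]\subset\mathcal B_R$ by
Proposition \ref{Pdown}. A $T_R$-separated family of such $s\in J$ therefore has at most
$CL^kR^{1-\gamma}/T_R$ members. A maximal family gives the covering.
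\end{proof}

We record a consequence of \eqref{bad}, \eqref{tau} and Proposition \ref{Pdown}. For each
$\sigma\in(0,1]$ there is a level $R_\sigma$, independent of $n$, such that for all $s\ge\sigma$
\begin{equation}\label{calm}
\rho\le R_\sigma\quad\text{on some interval }[t',t'+R_\sigma^{-\gamma-1}]\subset[s-\sigma,s].
\end{equation}

\begin{prop}\label{Psmall}
{\rm(a)} For each $\sigma\in(0,1]$ there is $\varepsilon_\sigma>0$, independent of $n$, such that
$\|\rho(s)\|_\infty\le32R_\sigma$ whenever $s\ge\sigma$ and
$\int_{s-\sigma}^{s+1}D\,dt\le\varepsilon_\sigma$.

{\rm(b)} If $\|\rho_0\|_\infty+\|u_0\|_{H^1}\le M$, then $\rho\le2M+R_0$ on $[0,\sigma_M]$, where
$\sigma_M>0$ is independent of $n$.
\end{prop}

\begin{proof}
(a) Let $R=32R_\sigma$ and take $t'$ from \eqref{calm}. Then $Q_{R/32}(t')=0$, and by \eqref{Q}
$Q_{R/32}\le C\varepsilon_\sigma$ on $[t',s]$. For small $\varepsilon_\sigma$, every time in
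$[t',s]$ is thus $R$-good. Apply Lemma \ref{Lstep} successively with $t=t'+j\theta'T_R$,
$j=0,1,\dots$, until $s$ is reached.

(b) As long as $\rho\le2M+R_0$ on $[0,t]$ and $t\le1$, \eqref{X2} gives
$\sup_{[0,t]}X+\int_0^t(B+s\|\dot u\|_{H^1}^2)ds\le C_M$. By \eqref{rep},
$\|F\|_\infty\le C\|F\|_2+C\|\rho\dot u\|_3\le C_M(1+B^{1/4}\|\dot u\|_{H^1}^{1/2})$. Hence
$\int_0^t\|F\|_\infty\le C_Mt^{1/4}$, and the claim follows from \eqref{Lam} by continuity.
\end{proof}

When $\beta=1$, Proposition \ref{Pcover} leaves logarithmically many intervals. A further argument
removes them.

\begin{prop}\label{Pone}
If $\beta=1$ and $\sigma\in(0,1]$, there is $C(\sigma)$ such that $\rho\le C(\sigma)$ on
$[\sigma,\infty)$ for all $n\ge C(\sigma)$.
\end{prop}

\begin{proof}
Fix $s\ge\sigma$, take $t'$ from \eqref{calm}, and let constants depend on $\sigma$. Let
$R=2^j\le n$ with $j\ge j_0$, where $j_0$ is a large constant. Suppose that $\|\rho\|_\infty$
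reaches the value $R$ in $[t',s]$, and let $t_j$ be the first such time. Then $t_j-T_R\ge t'$, and
$\nu(\rho)$ is comparable to $1+\rho$ on $[t',t_j]$.

We first bound $N=1+\|\rho-\tilde\rho\|_{p+1}$ on $[t',t_j]$, where $p=2\gamma+1$. Let
$\psi=K_1*(\rho u)$ and $\Theta=(\Lambda(\rho)+\psi)_+$. By \eqref{rep}, \eqref{Lam} and \eqref{en},
$$
(\partial_t+u\cdot\nabla)(\Lambda(\rho)+\psi)=\tilde P-P-\phi_1*F+\Gamma\le C\sqrt U+|\Gamma|,
$$
where $\Gamma=u^i\partial_iK_1*(\rho u)-\partial_iK_1*(\rho u^iu)$. The commutator of a
Calder\'on--Zygmund operator with a BMO function is bounded on $L^{p+1}$ \cite{CRW}. Combining this
with H\"older's inequality, $\rho\le R$ and \eqref{sob},
$$
\|\Gamma\|_{p+1}\le C\|\nabla u\|_2\|\rho u\|_{p+1}
\le C\sqrt U\big(\|u\|_{p+1}+R^{\frac{p+1}L}N\|u\|_L\big)\le C\sqrt L\,UN .
$$
For $2\le q\le p+1$, Young's inequality and the bound for $\|\sqrt\rho u\|_2$ give
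$\|\psi\|_q\le CN^{1/2}$, and hence $\|\Theta\|_q\le CN$. Let $\Phi=1+\int\rho\Theta^p$. Then
$\Phi\le CN^{p+1}$ and
$$N^{p+1}\le C+C\int\rho\Lambda(\rho)_+^p\,dx\le C\Phi+CN^{1+p/2},$$
so $\Phi$ is comparable to $N^{p+1}$. Consequently
$\Phi'\le C\int\rho\Theta^{p-1}(\sqrt U+|\Gamma|)\le C\sqrt L\,U\Phi$. It follows that
$\int(P-\tilde P)^2\le CN^{p+1}\le\exp(C\sqrt L)$ on $[t',t_j]$.

By \eqref{start} there is an admissible interval $I=[t_0,t_j]$ with $|I|\ge T_R/2$. Consider a
particle with density $R$ at time $t_j$. During $I$, its density either stays above $R/2$ or
passes from $R/2$ to $R$. In both cases \eqref{Lam} gives $\int_I\|F\|_\infty\ge cR$. Since
$L\Pi|I|\le CL\exp(C\sqrt L)R^{1-\gamma}$ is small, Lemma \ref{Lflux} with $S=I$ yields
$$2^{-j}\int_{t'}^{t_j}\|\rho\|_\infty D\,dt\ge c/j .$$
As $\|\rho(t)\|_\infty\le2^j$ for $t\in[t',t_j]$, the sum of the left sides over all $j$ is at most
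$2E$. The harmonic series diverges, so only a bounded number of levels can be reached.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S3}
By truncation and mollification, choose $\rho_0^n>0$ with $\rho^n_0-\tilde\rho\in C_c^\infty$,
$\rho_0^n\to\rho_0$ in $L^1_{loc}$ and $\int G(\rho_0^n)\to\int G(\rho_0)$. Then choose
$u_0^n\in C_c^\infty$ with $\sqrt{\rho_0^n}u_0^n\to\sqrt{\rho_0}u_0$ in $L^2$. If
$\rho_0\in L^\infty$ and $u_0\in H^1$, we also arrange that $\rho_0^n\le\|\rho_0\|_\infty$ and
$u_0^n\to u_0$ in $H^1$. Let $(\rho^n,u^n)$ be the global smooth solution with viscosity $\nu_n$
and these data. Section \ref{S2} applies with $E=E_0+1$. For $n\ge R$, the numbers $\nu(R)$ and
$T_R$ do not depend on $n$, and are comparable to $R^\beta$ and $R^{\beta-\gamma}$.

\medskip\noindent\textbf{The singular set.}
Pass to a diagonal subsequence along which, for each integer $j\ge0$ and each dyadic $R\ge R_0$,
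the integrals $\int_j^{j+1}D^n$ converge to a number $\delta_j$, and the centers of the intervals
given by Proposition \ref{Pcover} for $J=[j,j+1]$ are constant in number and converge. Let
$\mathcal O$ be the open set of those $t>0$ which have a neighborhood on which
$\|\rho^n\|_\infty$ is bounded uniformly in $n$. Define $\Sigma=(0,\infty)\setminus\mathcal O$.

Since $\sum\delta_j\le E$, Proposition \ref{Psmall}(a) with $\sigma=1$ shows that, for all but at
most $C$ values of $j$, we have $\rho^n\le C$ on $[j,j+1]$ for large $n$. So $\Sigma$ is contained
in at most $C$ unit intervals. Moreover, for each $j$ and each dyadic $R\ge R_0$ there is a set
$\Sigma_{j,R}$, the union of at most $1+CL^kR^{1-\beta}$ closed intervals of length $3T_R$, such
that
\begin{equation}\label{lim}
\rho^n\le R\quad\text{on }[j,j+1]\setminus\Sigma_{j,R}\quad\text{for all large }n .
\end{equation}
For $\beta<1$ this gives \eqref{cover}, on taking $R$ comparable to $r^{-1/(\gamma-\beta)}$. For
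$\beta>1$ and large $R$, the number of intervals in Proposition \ref{Pcover} is less than one.
Hence $\rho^n\le R$ on $[T_R,\infty)$, and $\Sigma=\emptyset$. For $\beta=1$, Proposition
\ref{Pone} shows that $\Sigma=\emptyset$. In all cases $|\Sigma|=0$.

\medskip\noindent\textbf{The limit of the velocities.}
Let $I\subset\mathcal O$ be a compact interval. We apply Lemma \ref{LHoff} on a neighborhood of
$I$. It provides times to the left of $I$ at which $W^n$ is bounded, and then \eqref{X2} bounds
$\sup_IW^n+\int_I\|\dot u^n\|_{H^1}^2$. With \eqref{mom} and the div-curl estimate, it follows that
the approximate solutions are bounded in the spaces \eqref{reg}. By \eqref{dots}, $u^n_t$ and
$Z^n_t$ are bounded in $L^2(\R^2\times I)$. Along a further subsequence, $u^n$ and $Z^n$ converge in
$C(I;L^2_{loc})$ for every such $I$. Since $u^n$ is bounded in $L^2_{loc}([0,\infty);H^1)$ and
$|\Sigma|=0$, we also have $u^n\to u$ in $L^1_{loc}(\R^2\times[0,\infty))$.

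\medskip\noindent\textbf{The limit of the densities.}
From now on $\nu$, $\Lambda$ and $\tau_R$ refer to $2\mu+\lambda$, which agrees with $\nu_n$ on
$[0,n]$.

\begin{lem}\label{Lcomp}
For every $t\in\mathcal O$, the sequence $\rho^n(\cdot,t)$ converges in $L^1_{loc}(\R^2)$.
\end{lem}

\begin{proof}
We have $\rho^n(\cdot,t)\le\bar R$ for some $\bar R$ and all $n$. Fix a ball $\mathcal D$ and
$\eta>0$. By symmetry it suffices to show that the measure of
$$\mathcal A=\mathcal A_{nm}=\{x\in\mathcal D:\rho^n(x,t)\ge\rho^m(x,t)+\eta\}$$
tends to zero as $n,m\to\infty$. Constants may now depend on $t,\bar R,\eta,\mathcal D$.

For $i\in\{n,m\}$ let $y_i(s,x)$, $0\le s\le t$, be the path of $u^i$ with $y_i(t,x)=x$. Let
$\varrho_i(s)=\rho^i(y_i,s)$ and $J_i(s)=\det\nabla_xy_i=\varrho_i(t)/\varrho_i(s)$. Since
$2\partial_s\sqrt{J_i}=\sqrt{J_i}\,\dv u^i(y_i,s)$, a change of variables gives
$\|\sup_s|\sqrt{J_i}-1|\|_2\le\int_0^t\|\dv u^i\|_2ds\le C$. Hence, for large $R$,
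\begin{equation}\label{jac}
|\{x:\sup_sJ_i>R\}|\le C/R .
\end{equation}
By \eqref{H1}--\eqref{H2} there is $C_3$ such that
\begin{equation}\label{mono}
P(r)-P(r')\ge-C_3\min\{1,\Lambda(r)-\Lambda(r')\}\qquad\text{for }r\ge r'>0 .
\end{equation}
Fix a large $R$, let $n,m\ge R$, and define $j_R\in(0,1)$ by
$2\mu\log(1/j_R)=\Lambda(R)-\Lambda(\eta)+C_3t+2$. For $x\in\mathcal A$, let $s_*=s_*(x)$ be the
infimum of those $s\in[0,t]$ for which $\varrho_n<R$, $\varrho_m<R$ and $J_m>j_R$ on $[s,t]$. On
$[s_*,t]$ we have $J_n\ge\eta/R$ and $J_m\ge j_R$. So, for $g\ge0$ and $s\in[0,t]$,
\begin{equation}\label{comp}
\int_{\mathcal A\cap\{s_*\le s\}}g(y_i(s,x))\,dx\le C_R\int_{\{\rho^i(s)\le R\}}g\,dx,\qquad i\in\{n,m\}.
\end{equation}

\emph{Step 1.} We claim that, as $n,m\to\infty$ with $R$ fixed, both
$$\sup_{[s_*,t]}|y_n-y_m|\qquad\text{and}\qquad
\mathcal E(x)=\int_{s_*}^t|F^n(y_n,s)-F^m(y_m,s)|\,ds,$$
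extended by zero outside $\mathcal A$, tend to zero in measure. By \eqref{comp}, the lengths of
the two paths on $[s_*,t]$ are bounded in $L^2(\mathcal A)$. After discarding a set of arbitrarily
small measure, we may therefore work on the set $\mathcal A'$ where both paths stay in a fixed ball
$\mathcal D'$. Let $\delta=\frac1n+\|u^n-u^m\|_{L^1(\mathcal D'\times(0,t))}$, which tends to zero.
Recall that $|v(x)-v(x')|\le C|x-x'|(\mathbf M|\nabla v|(x)+\mathbf M|\nabla v|(x'))$, where
$\mathbf M$ is the maximal operator. Thus
$$
\Big|\partial_s\log\Big(1+\frac{|y_n-y_m|}\delta\Big)\Big|
\le\frac{|u^n-u^m|(y_n)}\delta+C\,\mathbf M|\nabla u^m|(y_n)+C\,\mathbf M|\nabla u^m|(y_m).
$$
By \eqref{comp} and the $L^2$ bound for $\mathbf M$, the integral
$\int_{\mathcal A'}\sup_{[s_*,t]}\log(1+|y_n-y_m|/\delta)\,dx$ stays bounded. This proves the claim
for the paths.

The functions $F^i1_{\{\rho^i\le R\}}$ are bounded in $L^2(\R^2\times(0,t))$. Let
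$\mathcal I\subset\mathcal O\cap(0,t]$ be compact. By \eqref{comp}, the times outside $\mathcal I$
contribute at most $C_R|(0,t)\setminus\mathcal I|^{1/2}$ to $\int_{\mathcal A}\mathcal E$. This can
be made arbitrarily small, since $|\Sigma|=0$. For $s\in\mathcal I$ we use
$$|F^n(y_n)-F^m(y_m)|\le|F^n-F^m|(y_n)+C\|\nabla F^m\|_4|y_n-y_m|^{1/2}.$$
The first term tends to zero in $L^1$ by \eqref{comp}, and $\|\nabla F^m\|_4$ is bounded in
$L^2(\mathcal I)$. The claim follows.

\emph{Step 2.} Let $c_0=\min\{1,\mu\eta e^{-C_3t}/\bar R\}$. In view of Step 1 and \eqref{jac}, we
now consider only those $x\in\mathcal A$ for which
\begin{equation}\label{keep}
\mathcal E(x)\le c_0/2,\qquad\sup_sJ_n\le R,\qquad\sup_sJ_m\le R .
\end{equation}
Put $\xi=\Lambda(\varrho_n)-\Lambda(\varrho_m)$, so that $\xi(t)\ge2\mu\eta/\bar R$. By \eqref{Lam},
on $[s_*,t]$
$$-\xi'=P(\varrho_n)-P(\varrho_m)+F^n(y_n,s)-F^m(y_m,s).$$
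Integrating backwards from $t$ and using \eqref{mono}, we get
\begin{equation}\label{xi}
\xi(s)\ge e^{-C_3t}\xi(t)-\mathcal E\ge c_0,\qquad\xi(s)\ge\xi(t)-C_3t-1\qquad(s_*\le s\le t).
\end{equation}
In particular $\varrho_m<\varrho_n\le R$. Since $\varrho_n(t)\ge\eta$, the definition of $\xi$ gives
\begin{equation}\label{mm}
\Lambda(\varrho_m(s))-\Lambda(\varrho_m(t))\le\Lambda(R)-\Lambda(\eta)-(\xi(s)-\xi(t)).
\end{equation}
When $J_m(s)\le1$, the left side is at least $2\mu\log(1/J_m(s))$. So \eqref{xi} shows that
$J_m>j_R$ on $[s_*,t]$. Hence either $s_*=0$ or $\varrho_n(s_*)=R$.

\emph{Step 3: the case $s_*=0$.} Here $\varrho_n(0)\in[\eta/R,R]$ and $\xi(0)\ge c_0$. Therefore
$\rho_0^n(y_n(0))-\rho_0^m(y_m(0))\ge c(R)>0$. On the other hand, for any continuous $g$ this
difference is at most
$$|\rho_0^n-g|(y_n(0))+|g(y_n(0))-g(y_m(0))|+|g-\rho_0^m|(y_m(0)).$$
Take $g$ close to $\rho_0$ in $L^1(\mathcal D')$. By \eqref{comp} and Step 1, the measure of the
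set of such $x$ tends to zero.

\emph{Step 4: the case $\varrho_n(s_*)=R$.} Let $s'\in(s_*,t)$ be the first time at which
$\varrho_n=R/2$. Then $\int_{s_*}^{s'}\dv u^n(y_n,s)ds=\log2$. If $s'-s_*\le L^2\tau_R$, the
Cauchy--Schwarz inequality gives
$$
\int_{s_*}^{s'}\nu(\varrho_n)(\dv u^n)^2(y_n,s)\,J_n\,ds\ge\frac{c\,\nu(R)}{RL^2\tau_R}=cL^{-2}R^{\gamma-1}.
$$
The integral of the left side in $x$ is at most $E$. These $x$ therefore form a set of measure at
most $CL^2R^{1-\gamma}$.

Suppose finally that $s'-s_*>L^2\tau_R$. Treating $\varrho_m\ge R/4$ and $\varrho_m<R/4$
separately, we see that $P(\varrho_n)-P(\varrho_m)\ge c\tau_R^{-1}\min\{\xi,\nu(R)\}$ on
$[s_*,s']$. Let
$$z(s)=\frac{c_0}2+\int_s^{s'}(P(\varrho_n)-P(\varrho_m)).$$
By \eqref{keep} and \eqref{xi}, $\xi(s)\ge\xi(s')+z(s)-c_0\ge z(s)$. Hence
$-z'\ge c\tau_R^{-1}\min\{z,\nu(R)\}$. Going backwards from $s'$, $z$ exceeds $\nu(R)$ within a
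time $CL\tau_R$, and then grows at least linearly. Thus $z(s_*)\ge cL^2\nu(R)$, and
$\xi(s_*)-\xi(t)\ge cL^2\nu(R)-C$. As $\Lambda(R)\le CL\nu(R)$, \eqref{mm} gives
$\Lambda(\varrho_m(t))-\Lambda(\varrho_m(s_*))\ge cL^2$. Since $\nu$ is bounded on $[0,\bar R]$, this
means that $\log J_m(s_*)\ge cL^2$. For large $R$ this contradicts \eqref{keep}.

Altogether $\limsup_{n,m\to\infty}|\mathcal A_{nm}|\le C(R^{-1}+L^2R^{1-\gamma})$, and we let
$R\to\infty$.
\end{proof}

\noindent\textbf{Conclusion.}
By \eqref{en} and $\nu_n(s)\le C(1+s^\gamma)$, the quantities
$$\rho^n,\quad\rho^nu^n,\quad\rho^nu^n\otimes u^n,\quad P(\rho^n),\quad\nabla u^n,\quad\nu_n(\rho^n)\dv u^n$$
are bounded in $L^2(0,T;L^1(\mathcal D))$ for every $T$ and every ball $\mathcal D$. A set of times
of small measure thus contributes uniformly little to the weak formulation. On compact subsets of
$\mathcal O$ these quantities converge weakly to the corresponding expressions in $(\rho,u)$, where
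$\rho$ is the limit in Lemma \ref{Lcomp}. As $|\Sigma|=0$, the pair $(\rho,u)$ solves \eqref{NS}.
The same argument gives \eqref{ren}, and identifies the limit of $Z^n$ with $(F,\omega)$.

The sequences $\rho^n$ and $\rho^nu^n$ are bounded, uniformly in time, in $L^\gamma_{loc}$ and
$L^{2\gamma/(\gamma+1)}_{loc}$ respectively. By the equations they are equicontinuous in time as
distributions. So they converge weakly at every $t\ge0$, to weakly continuous limits with the
right initial values. Lower semicontinuity gives \eqref{EI} for $t\in\mathcal O$, the regularity
\eqref{reg}, and $\|\rho(t)\|_\infty\le\liminf\|\rho^n(t)\|_\infty$ for all $t$.

The bounds for $\rho^n$ obtained above now give the remaining assertions of (1) and (3), and
Proposition \ref{Psmall} gives (4). For $\beta<1$, \eqref{lim} implies
$$|\{t\in[j,j+1]:\|\rho(t)\|_\infty>R\}|\le CL^kR^{1-\gamma}.$$
Summing over dyadic $R$, we get \eqref{int} with $k+2$ in place of $k$. This proves Theorem
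\ref{T1}. \hfill$\square$

\section{Persistence of large densities}\label{S4}
\textbf{Proof of Theorem \ref{T2}.}
Take $u_0=0$ and $\rho_0=\tilde\rho+(|x|\log(1/|x|))^{-2/\gamma}1_{\{|x|<1/4\}}$. The energy is
finite. For large $R$, the set $\{\rho_0\ge2R\}$ contains a disc of radius
$cR^{-\gamma/2}/\log R$. Hence $Q_R(0)\ge cR^{-\gamma}(\log R)^{-2}$.

Let $(\rho,u)$ be a renormalized weak solution, and use \eqref{ren} with $b(s)=h(s/R)$. By
\eqref{EI}, $b(\rho)$ and $b(\rho)u$ belong to $L^\infty(0,\infty;L^1)$, so we may integrate over
$\R^2$. Thus $Q_R$ agrees almost everywhere with a locally absolutely continuous function, which
starts from $Q_R(0)$ and satisfies the second inequality in \eqref{Q} with $\nu=2\mu+\lambda$. It
follows that
$$\sqrt{Q_R(t)}\ge cR^{-\gamma/2}(\log R)^{-1}-C\sqrt{tE_0}\,R^{-\beta/2}\qquad\text{for a.e. }t .$$
The right side is positive for $t<c'R^{\beta-\gamma}(\log R)^{-2}$, and $Q_R(t)>0$ means that
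$\|\rho(t)\|_\infty>R$. \hfill$\square$

\end{document}
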